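# Quasi-isometries of cusped spaces preserve the cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let two groups act cusp-uniformly on Gromov hyperbolic spaces $X$ and $X'$. We prove that every quasi-isometry $X\to X'$ coarsely preserves the thick parts and the horoballs, unless $X$ is quasi-isometric to a rank one symmetric space or to the 3-regular tree. No assumption is made on the geometry of the horoballs or on the peripheral subgroups. Consequently, two finitely generated relatively hyperbolic pairs have quasisymmetric Bowditch boundaries if and only if they are quasi-isometric as pairs or are, up to finite kernels, lattices in the same rank one group.

## 1. Introduction

All hyperbolic spaces in this paper are proper, geodesic and visual, and have at least three boundary points. A properly discontinuous isometric action of $\Gamma$ on such a space $X$ is *cusp-uniform* if there is an equivariant family of disjoint open horoballs $H_p$, centred at the parabolic points $p\in\Pi\subset\partial X$, such that $\Gamma$ acts cocompactly on the *thick part*
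$$T=X\setminus\bigcup_{p\in\Pi}H_p .$$
We allow $\Pi=\emptyset$. Let $\mathbb P$ represent the finitely many conjugacy classes of maximal parabolic subgroups. Following Healy and Hruska [HH], we call $X$ a *weak cusped space* for the relatively hyperbolic pair $(\Gamma,\mathbb P)$. Our pairs are thus non-elementary and have infinite peripheral subgroups.

Examples are the Groves–Manning cusped Cayley graphs and the universal covers of finite volume manifolds of pinched negative curvature. We call $(\Gamma,\mathbb P)$ a *lattice pair* for a negatively curved symmetric space $\mathbb X$ if $\Gamma$ maps with finite kernel onto a lattice in $\operatorname{Isom}(\mathbb X)$ and $\mathbb P$ represents the maximal parabolic subgroups of this action.

### Previous results

Healy and Hruska proved two theorems about finitely generated pairs and their cusped Cayley graphs, or more generally spaces whose horoballs have constant horospherical distortion.

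* A quasi-isometry of pairs extends to a quasi-isometry of cusped spaces [HH, Theorem 1.2].
* The cusped space is quasi-isometric to $\mathbb X$ if and only if the pair is a lattice pair for $\mathbb X$ [HH, Theorem 1.3]. For $\mathbb H^3$ this is due to Cannon and Cooper.

Mackay and Sisto [MS] proved a converse to the first theorem for boundary quasisymmetries that are assumed to respect the shadows of horoballs. See also Sardar [Sa].

The strongest result I know that makes no such assumption is due to Groves, Stark, Walsh and Whyte [GSWW]. They show that if a proper space with a standard horoball over an infinite finitely generated group is quasi-isometric to a *finitely generated group*, then it is quasi-isometric to a rank one symmetric space. This is a coarse version of [CCMT, Theorem E]. For maps between weak cusped spaces, it settles the case where one space has standard horoballs and the other has no cusps.

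### New results

Call a space *exceptional* if it is quasi-isometric to a negatively curved symmetric space or to the 3-regular tree.

**Theorem A.** *Let $X$ and $X'$ be weak cusped spaces for $(\Gamma,\mathbb P)$ and $(\Gamma',\mathbb P')$, and suppose that $X$ is not exceptional. For all $L,A$ there is $R$ such that every $(L,A)$-quasi-isometry $f\colon X\to X'$ has the following properties.*

1. *The Hausdorff distance between $f(T)$ and $T'$ is at most $R$.*
2. *The boundary map $\partial f$ sends $\Pi$ onto $\Pi'$.*
3. *For each $p\in\Pi$, the Hausdorff distance between $f(H_p)$ and $H'_{\partial f(p)}$ is at most $R$.*
4. *If $\Gamma$ and $\Gamma'$ are finitely generated, then $f$ induces a quasi-isometry of pairs $(\Gamma,\mathbb P)\to(\Gamma',\mathbb P')$.*

Here both spaces may have cusps, the horoballs are arbitrary, and (1)–(3) do not require finite generation. Both exceptions are necessary. Non-uniform rank one lattices act cusp-uniformly on symmetric spaces, and $\mathrm{SL}_2(\mathbb F_2[t])$ acts cusp-uniformly on the 3-regular tree. In these examples (1) already fails for isometries.

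The theorem gives the exact converse of the extension theorem of [HH].

**Corollary B.** *Let $(\Gamma,\mathbb P)$ and $(\Gamma',\mathbb P')$ be finitely generated relatively hyperbolic pairs, with cusped Cayley graphs $X$ and $X'$. The following are equivalent.*

1. *$X$ and $X'$ are quasi-isometric.*
2. *$\partial X$ and $\partial X'$ are quasisymmetric.*
3. *The pairs are quasi-isometric, or both are lattice pairs for the same symmetric space.*

*If $(\Gamma,\mathbb P)$ is not a lattice pair, then the natural maps $\operatorname{QI}(\Gamma,\mathbb P)\to\operatorname{QI}(X)\to\operatorname{QS}(\partial X)$ are isomorphisms.*

Here $\operatorname{QI}$ denotes the group of self-quasi-isometries modulo bounded distance, and $\operatorname{QS}$ the group of quasisymmetries. The next corollary strengthens the lattice recognition theorems [HH, Theorem 1.3] and [GSWW, Theorem 1.1(3)].

**Corollary C.** *For a finitely generated relatively hyperbolic pair with $\mathbb P\ne\emptyset$, the following are equivalent.*

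1. *It is a lattice pair.*
2. *Some weak cusped space for it is quasi-isometric to a metric space whose isometry group acts coboundedly.*
3. *For some weak cusped space $X$, some quasisymmetry of $\partial X$ sends a parabolic point to a non-parabolic point.*

**Corollary D.** *Suppose that two complete finite volume manifolds of pinched negative curvature have quasi-isometric universal covers. Then their fundamental groups are quasi-isometric, or both are isomorphic to lattices in the isometry group of one negatively curved symmetric space.*

### Method

As in [GSWW], we take a limit deep inside a cusp. With standard horoballs of bounded geometry, the limit is described by Pansu's theorem on asymptotic cones of nilpotent groups. With arbitrary horoballs, we only obtain a homogeneous metric space. The main new ingredient is a theorem about such spaces.

A *quasi-dilation* of a metric space $Z$ is a homeomorphism $h$ fixing a point $o$ such that:

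* the iterates $h^k$, $k\in\mathbb Z$, are uniformly quasisymmetric;
* for some point $e$, the distance $d(o,h^ke)$ tends to $0$ as $k\to-\infty$ and to $\infty$ as $k\to+\infty$.

**Theorem E.** *Let $Z$ be a proper metric space with a transitive isometry group and a quasi-dilation. Suppose that some quasi-Möbius homeomorphism of $\hat Z=Z\cup\{\infty\}$ moves $\infty$. Then $Z$ is uniformly disconnected or is quasisymmetric to a Carnot group.*

For boundaries of Heintze groups, this follows from a theorem of Carrasco Piaggio [CP]. Freeman and Le Donne [FL] study related questions for Möbius and strongly quasi-Möbius maps. Theorem E assumes no algebraic structure and allows arbitrary distortion functions. Its proof uses a discrete form of the classical length–area method, applied to random isometric images of a chain.

## 2. Preliminaries

Balls are closed. The letters $C,c$ denote positive constants that may change from line to line, and $\asymp$ denotes equality up to such a factor.

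### 2.1. Maps and chains

Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ is *$\eta$-quasisymmetric* if
$$\frac{d(fx,fy)}{d(fx,fz)}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big).$$
It is *$\eta$-quasi-Möbius* if the analogous inequality holds for the cross-ratio $d(x,y)d(z,w)/(d(x,z)d(y,w))$. On the one-point compactification $\hat Z$ of an unbounded proper space, factors containing $\infty$ are omitted. We use the following standard facts [V, He].

* Both classes are closed under composition and inversion, quantitatively.
* A homeomorphism of unbounded proper spaces is quasisymmetric if and only if its extension fixing $\infty$ is quasi-Möbius, quantitatively.
* A quasi-Möbius map between bounded spaces is quasisymmetric.
* A sequence of uniformly quasi-Möbius homeomorphisms of $\hat Z$ that send uniformly separated triples to uniformly separated triples (one triple for each map) subconverges uniformly, together with its inverses, to a quasi-Möbius homeomorphism.

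An *$r$-chain of length $m$* is a sequence $z_0,\dots,z_m$ with $d(z_i,z_{i+1})\le r$. A space is *uniformly disconnected* if, for some $\varepsilon>0$, no distinct points $x,y$ are joined by an $\varepsilon d(x,y)$-chain. This property is a quasisymmetry invariant.

### 2.2. Quoted theorems

**(R1)** [BS, Theorem 5.2.17 and Corollary 7.2.3]. The $(L,A)$-quasi-isometries between two given hyperbolic spaces induce uniformly quasi-Möbius boundary homeomorphisms. If the boundaries are uniformly perfect, every quasisymmetry between them is induced by a quasi-isometry, unique up to bounded distance.

**(R2)** (David–Semmes [DS, Proposition 15.11]; see [Hr] for the quasi-Möbius form.) If an unbounded proper space $Z$ is doubling, uniformly perfect and uniformly disconnected, then $\hat Z$ is quasi-Möbius equivalent to the boundary of the 3-regular tree.

**(R3)** (Gleason–Montgomery–Zippin, Berestovskii, Mitchell; see [LD, §2].) A proper geodesic space of finite topological dimension with transitive isometry group is an equiregular sub-Finsler manifold. Its Gromov–Hausdorff tangents are sub-Finsler Carnot groups.

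**(R4)** [P, HKST]. Let $N$ be a Carnot group with first layer $V_1$ and homogeneous dimension $Q>1$. Let $u$ be a quasiconformal homeomorphism between open subsets of $N$. Then $u$ is Pansu differentiable almost everywhere, and $Du(x)$ is a graded automorphism. The map $u$ preserves null sets, the chain rule holds almost everywhere, and $|u(E)|=\int_E Ju$, where $Ju=|\det Du|$. The first-layer coordinates of $u$ lie in the horizontal Sobolev space $W^{1,Q}_{\rm loc}$, with horizontal derivative $Du|_{V_1}$.

**(R5)** (Capogna–Cowling [CC]; Cowling–Ottazzi [CO, Theorem 4.1].) Give $N$ a Carnot–Carathéodory metric. A quasiconformal map on a domain in $N$ whose Pansu differential is almost everywhere a similarity is smooth and conformal. It is the restriction of an affine map of $N$, unless $N$ is the Iwasawa nilpotent group of a rank one simple Lie group. In the Iwasawa case, which includes $N=\mathbb R^n$, the space $\hat N$ is quasi-Möbius equivalent to the boundary of the corresponding symmetric space.

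### 2.3. Cusp-uniform actions

We recall standard facts from [B2, §6] and [HH, §§3–5]. The group $\Gamma$ and the set $\Pi$ are countable, and $\partial X$ is perfect. The group $\Gamma$ contains a loxodromic element and fixes no point of $\partial X$. For $p\in\Pi$, the stabilizer $\Gamma_p$ acts cocompactly on $\partial X\setminus\{p\}$.

Every point $\xi\notin\Pi$ is *conical*. This means that there are $\gamma_j\in\Gamma$ and points $\alpha\ne\alpha'$ such that $\gamma_j\xi\to\alpha$, and $\gamma_j\to\alpha'$ locally uniformly away from $\xi$. Equivalently, a ray to $\xi$ returns to a bounded neighbourhood of $T$ at arbitrarily late times.

Each horoball has a 1-Lipschitz height function $\beta_p$, the negative of a Busemann function, with
$$\{\beta_p>C\}\subset H_p\subset\{\beta_p\ge -C\}.$$
Along any geodesic directed towards $p$, the function $\beta_p$ increases at unit speed up to an additive error $C$. It is $\Gamma_p$-invariant up to $C$. These constants do not depend on $p$.

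Let $S_p$ be the frontier of $H_p$. It lies in $T$, because the horoballs are open and disjoint. By visuality, each point of $X$ is uniformly close to a line ending at $p$, and each such line meets $S_p$. Hence
$$d(x,T)=d(x,S_p),\qquad |d(x,T)-\beta_p(x)|\le C\qquad(x\in H_p).\tag{2.1}$$

For small $\varepsilon>0$ there is a proper unbounded metric $d_p$ on $\partial X\setminus\{p\}$ with
$$d_p(a,b)\asymp\exp\big(\varepsilon\,\beta_p(w(a,b,p))\big),\tag{2.2}$$
where $w(a,b,p)$ is a centre of the ideal triangle $abp$. The identification of its one-point compactification with $\partial X$ is quasi-Möbius [BS, Chapters 3 and 5]. Replacing $d_p(a,b)$ by $\sup_{g\in\Gamma_p}d_p(ga,gb)$, we make $d_p$ invariant under $\Gamma_p$. This changes it only by a bounded factor.

## 3. Proof of Theorem E

Let $G=\operatorname{Isom}(Z)$. It is locally compact and second countable, and it acts properly and transitively. In particular its orbit maps are open.

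Let $\mathcal M$ be the group of all quasi-Möbius homeomorphisms of $\hat Z$. It contains $G$ and moves $\infty$, so it is 2-transitive on $\hat Z$.

### 3.1. Normalization

The ratios $d(o,h^{k+1}e)/d(o,h^ke)$ are bounded, by uniform quasisymmetry applied to the triple $o,he,e$. So for each $R>0$ we can choose an iterate $h_R$ of $h$ with
$$R\le d(o,h_Re)\le C_0R .$$
By homogeneity, $Z$ is therefore uniformly perfect. Uniform quasisymmetry and this normalization also give:

> **(E)** The maps $h_R\colon(Z,d)\to(Z,d/R)$ and their inverses fix $o$. On balls about $o$ of any fixed radius, they are bounded and uniformly equicontinuous, uniformly in $R$.

By (E), all the sets $h_R^{-1}(B(o,R))$ lie in one compact ball. Hence there are finitely many nonempty open sets $U_i$ such that, for all $R$,
$$B(o,R)\subset\bigcup_i h_R(U_i),\qquad \operatorname{diam}h_R(U_i)\le R/2.\tag{3.1}$$
In particular $Z$ is doubling.

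Let $\lambda$ be a left Haar measure on $G$, and let $\mu$ be its image under $g\mapsto go$. Then $\mu$ is $G$-invariant, so $v(r)=\mu(B(x,r))$ does not depend on $x$. Doubling and uniform perfectness give
$$v(2r)\le Cv(r),\qquad v((3C_0+1)r)\ge2v(r).\tag{3.2}$$

We claim that for every $z\in Z$ and every Borel set $E$,
$$\lambda\{g: gz\in E\}=\mu(E).\tag{3.3}$$
If $z=ko$, the left side equals $\chi(k)\mu(E)$, where $\chi\colon G\to(0,\infty)$ is the modular homomorphism or its inverse. For $t>d(o,z)$, the condition $gz\in B(o,t)$ implies $go\in B(o,2t)$. So $\chi(k)\le v(2t)/v(t)\le C$. A bounded homomorphism to $(0,\infty)$ is trivial, which proves (3.3).

For large $Q\ge1$, the function $q(x,y)=v(d(x,y))^{1/Q}$ satisfies $q(x,z)\le2\max\{q(x,y),q(y,z)\}$. Frink's chain construction gives a $G$-invariant metric comparable to $q$ (see [He, Chapter 14]). By (3.2), this metric is proper and quasisymmetric to $d$, and its balls of radius $r$ have measure $\asymp r^Q$.

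The hypotheses and the conclusion of Theorem E are unchanged if we replace $d$ by this metric. We do so, keeping $G$, $\lambda$ and $\mu$, and choosing $h_R$ and $U_i$ anew. From now on,
$$\mu(B(x,r))\asymp r^Q\qquad(x\in Z,\ r>0).\tag{3.4}$$

### 3.2. Connectivity

**Lemma 3.1.** *Let $K\subset Z$ be compact with at least two points, and let $U,V\subset Z$ be nonempty open sets. There is $f\in\mathcal M$ such that $f(K)\subset Z$ and $f(K)$ meets both $U$ and $V$.*

*Proof.* Choose distinct points $x\in U$ and $y\in V$. Suppose first that $K$ has an interior point $go$, with $g\in G$. Then $gh_R$ sends $x$ and $y$ into $K$ for small $R$, and we take $f=(gh_R)^{-1}$.

Suppose now that $K$ has empty interior. Choose distinct $a,b\in K$ and $f_0\in\mathcal M$ with $f_0a=x$ and $f_0b=y$. Put $w=f_0^{-1}(\infty)$. If $w=\infty$, take $f=f_0$. Otherwise consider
$$O=\{g\in G: f_0ga\in U,\ f_0gb\in V\}.$$
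This is an open neighbourhood of the identity. So $O^{-1}w$ is a nonempty open set, and it is not contained in $K$. Choose $g\in O$ with $g^{-1}w\notin K$, and take $f=f_0g$. ∎

**For the rest of this section, assume that $Z$ is not uniformly disconnected.** Let $D_r(x,y)$ be the least length of an $r$-chain from $x$ to $y$. It is $G$-invariant and satisfies the triangle inequality. For sets $E,F$, let $D_r(E,F)$ be the minimum of $D_r$ over $E\times F$.

**Lemma 3.2.** *For all $x,y\in Z$ and $r>0$,*
$$D_r(x,y)\le C\big(1+(d(x,y)/r)^Q\big).$$

*Proof.* For each $k$ there is an $(R_k/k)$-chain from $o$ to a point at some distance $R_k>0$ from $o$. Stop it at its first point at distance at least $R_k$, and apply $h_{R_k}^{-1}$. By (E), the resulting chains lie in a fixed ball, their step sizes tend to zero, and their diameters are bounded below. A subsequential Hausdorff limit is a nondegenerate continuum in $Z$.

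By Lemma 3.1, for each pair $U_i,U_j$ in (3.1) there is then a continuum $K_{ij}\subset Z$ meeting both. By (E), there is $C_1$ with $h_R(K_{ij})\subset B(o,C_1R)$ for all $i,j,R$. Any two points of a continuum are joined inside it by arbitrarily fine chains. So (3.1) and homogeneity show that any $x,y$ with $d(x,y)\le R$ are joined by an $(R/2)$-chain in $B(x,C_1R)$, where we take $C_1\ge1$.

Apply this to each step of the chain, and iterate. For every $r>0$, we obtain an $r$-chain from $x$ to $y$ in $B(x,2C_1R)$.

Now let $r<R=d(x,y)$, and take a shortest such chain. Its points of even index are pairwise more than $r$ apart. By (3.4) there are at most $C(R/r)^Q$ of them. The case $r\ge d(x,y)$ is trivial. ∎

### 3.3. Transferring chains

The next lemma is the key estimate. After a small displacement of the endpoints, a quasisymmetric map increases chain distance by at most a constant factor, however fine the chain is.

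**Lemma 3.3.** *For each $\eta$ and $\Lambda\ge1$ there is $C$ with the following property. Let $0<r\le s$ and $r'>0$. Let $z_0,\dots,z_m$ be an $r$-chain of diameter at most $\Lambda s$, and let $\Omega$ be its closed $3s$-neighbourhood. Let $f\colon\Omega\to Z$ be an $\eta$-quasisymmetric embedding with*
$$\frac{\operatorname{diam}f(\Omega)}{r'}\le\Lambda\,\frac sr .$$
*Then*
$$D_{r'}\big(f(B(z_0,s)),\,f(B(z_m,s))\big)\le Cm .$$

*Proof.* Let $W=\{g\in G: d(gz_i,z_i)\le s\text{ for all }i\}$. This is a compact set. We first show that
$$\lambda(W)\ge cs^Q.\tag{3.5}$$
The set $W_0=\{g:d(gz_0,z_0)\le s\}$ has measure $\asymp s^Q$ by (3.3) and (3.4). Choose an $(s/4)$-net in the chain, and a Borel partition of $B(z_0,(\Lambda+1)s)$ into sets of diameter at most $s/2$. By doubling, both can be taken of cardinality bounded in terms of $\Lambda$.

Classify $g\in W_0$ by recording which piece contains the image of each net point. There are boundedly many classes. If $g$ and $g'$ are in the same class, then $d(gz_i,g'z_i)\le s$ for all $i$, so $g'\in gW$. Left invariance of $\lambda$ gives (3.5).

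Next, let $\{a_j\}$ be a maximal $r$-separated subset of the $s$-neighbourhood of the chain. Put $\ell_j=\operatorname{diam}f(B(a_j,2r))$. For $i\ne j$, quasisymmetry gives
$$\ell_j\le2\eta(2)\,d(fa_i,fa_j).$$
The balls $B\big(fa_j,\ell_j/(5\eta(2))\big)$ are therefore pairwise disjoint. They lie in a ball of radius $2\operatorname{diam}f(\Omega)$. By (3.4),
$$\sum_j\ell_j^Q\le C(\operatorname{diam}f(\Omega))^Q.\tag{3.6}$$

Let $g\in W$ and $i<m$. Then $gz_i\in B(a_j,r)$ for some $j$, and for this $j$ we have $d(fgz_i,fgz_{i+1})\le\ell_j$. Lemma 3.2 gives
$$D_{r'}(fgz_0,fgz_m)\le C\sum_{i<m}\Big(1+\sum_j\mathbf 1_{B(a_j,r)}(gz_i)\,(\ell_j/r')^Q\Big).$$
Average this inequality over $g\in W$. By (3.3)–(3.5), each indicator has average at most $C(r/s)^Q$. By (3.6), the average of the right side is at most
$$Cm\Big(1+\Big(\frac rs\cdot\frac{\operatorname{diam}f(\Omega)}{r'}\Big)^Q\Big)\le Cm(1+\Lambda^Q).$$
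Some $g\in W$ satisfies this bound. Since $gz_0\in B(z_0,s)$ and $gz_m\in B(z_m,s)$, the lemma follows. ∎

### 3.4. Chain distance depends only on the ratio of scales

For $0<t\le1$ put
$$\nu(t)=\min\{D_t(x,y): d(x,y)\ge1\}.$$
The function $\nu$ is finite and nonincreasing, and $\nu(t)\ge1/t$. Moreover,
$$\frac14\cdot\frac{t'}t\le\frac{\nu(t)}{\nu(t')}\le C\Big(\frac{t'}t\Big)^Q\qquad(0<t\le t'\le1).\tag{3.7}$$
For the upper bound, refine each step of a $t'$-chain using Lemma 3.2. For the lower bound, let $j=\lfloor t'/t\rfloor$, and keep every $j$-th point and the last point of an optimal $t$-chain. Since $\nu(t)\ge j$, this gives
$$\nu(t')\le\lceil\nu(t)/j\rceil\le2\nu(t)/j\le4(t/t')\nu(t).$$

**Proposition 3.4.** *Whenever $0<r\le d(x,y)$, we have $D_r(x,y)\asymp\nu\big(r/d(x,y)\big)$.*

*Proof of the lower bound.* We may assume $x=o$. Put $R=d(o,y)$. By (E), there is $\tau\ge2$ such that, for all $R'$,
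$$h_{R'}(B(o,2))\subset B(o,\tau R'),\qquad h_{R'}^{-1}(B(o,R'/\tau))\subset B(o,1).$$
Put $R'=R/(2\tau)$, $s=R/(2\tau^2)$ and $f=h_{R'}^{-1}$. If $r>s$, then $\nu(r/R)$ is bounded and there is nothing to prove.

Suppose $r\le s$. Take a shortest $r$-chain from $o$ to $y$, and stop it at its first point $z_m$ with $d(o,z_m)\ge R$. The stopped chain lies in $B(o,2R)$. Its $3s$-neighbourhood lies in $B(o,3R)$, whose image under $f$ has uniformly bounded diameter by (E). So Lemma 3.3 applies with $r'=r/R$ and uniform constants.

The set $f(B(o,s))$ lies in $B(o,1)$. The set $f(B(z_m,s))$ misses $B(o,2)$, because $B(z_m,s)$ misses $B(o,R/2)$. Hence $\nu(r/R)\le Cm\le CD_r(o,y)$.

*Proof of the upper bound.* We first claim that
$$D_{tR}\big(B(x,R/4),B(y,R/4)\big)\le C\nu(t)\qquad\text{if }d(x,y)\le R,\ 0<t\le1.\tag{3.8}$$
Suppose not. Then there are $t_k,R_k,x_k,y_k$ for which the left side divided by $\nu(t_k)$ tends to infinity. Lemma 3.2 forces $t_k\to0$. We may assume $x_k=o$.

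By (E), after passing to a subsequence, $h_{R_k}^{-1}(y_k)$ converges. Again by (E), there are nonempty open sets $U,V$ such that, for large $k$,
$$h_{R_k}(U)\subset B(o,R_k/4),\qquad h_{R_k}(V)\subset B(y_k,R_k/4).$$

Let $c_k$ be a $t_k$-chain of length $\nu(t_k)$ from $o$ to a point at distance at least 1. By minimality it lies in $B(o,2)$. After passing to a subsequence, $c_k$ converges in the Hausdorff metric to a compact set $K$ of diameter at least 1.

Lemma 3.1 gives $f\in\mathcal M$ and $a,b\in K$ with $f(K)\subset Z$, $fa\in U$ and $fb\in V$. Fix $s>0$ so small that $f$ is finite on the closed $4s$-neighbourhood $\Omega_0$ of $K$, and
$$f(B(a,2s))\subset U,\qquad f(B(b,2s))\subset V.$$
The restriction $f|_{\Omega_0}$ is quasisymmetric. So the maps $h_{R_k}f|_{\Omega_0}$ are uniformly quasisymmetric, and by (E) their images have diameter at most $CR_k$.

For large $k$ we have $t_k\le s$, and $c_k$ is within Hausdorff distance $s$ of $K$. Thus $c_k$ has a subchain joining $B(a,s)$ and $B(b,s)$, whose $3s$-neighbourhood lies in $\Omega_0$. Apply Lemma 3.3 to this subchain and to $h_{R_k}f$, with $r=t_k$ and $r'=t_kR_k$. The data $\eta$ and $\Lambda$ do not depend on $k$. We obtain
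$$D_{t_kR_k}\big(B(o,R_k/4),B(y_k,R_k/4)\big)\le C\nu(t_k),$$
a contradiction. This proves (3.8).

Now put $D^*(r,R)=\sup\{D_r(x,y):d(x,y)\le R\}$. By (3.8),
$$D^*(r,R)\le C\nu(r/R)+2D^*(r,R/4)\qquad(r\le R).$$
Let $k_0\ge0$ be least with $4^{-k_0}R\le r$. Then $D^*(r,4^{-k_0}R)\le1$, and $2^{k_0}\le2(R/r)^{1/2}\le2\nu(r/R)$. Iterating and using (3.7),
$$D^*(r,R)\le C\sum_{0\le k<k_0}2^k\nu(4^kr/R)+2^{k_0}\le\Big(4C\sum_{k\ge0}2^{-k}+2\Big)\nu(r/R).\qquad∎$$

### 3.5. A geodesic metric

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$, and define
$$\rho(x,y)=\lim_{k\to\omega}\frac{D_{1/k}(x,y)}{\nu(1/k)}.$$
Put $\theta(t)=\max\{t,t^Q\}$. For $y,z\ne x$, Proposition 3.4 and (3.7) give
$$\frac{c}{\theta(1/d(x,y))}\le\rho(x,y)\le C\theta(d(x,y)),\qquad\frac{\rho(x,y)}{\rho(x,z)}\le C\theta\Big(\frac{d(x,y)}{d(x,z)}\Big).$$
So $\rho$ is a proper $G$-invariant metric that is quasisymmetric to $d$.

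We show that $\rho$ has midpoints. Given $x\ne y$, let $z_k$ be a middle point of a shortest $(1/k)$-chain from $x$ to $y$. Since $D_{1/k}(x,z_k)\le D_{1/k}(x,y)$, Proposition 3.4 and (3.7) show that $(z_k)$ is bounded. Let $z=\lim_\omega z_k$. The same estimates give
$$\frac{D_{1/k}(z,z_k)}{\nu(1/k)}\le\frac1k+C\theta(d(z,z_k)),$$
and the right side has $\omega$-limit zero. Hence $\rho(x,z)=\rho(z,y)=\rho(x,y)/2$. A complete metric space with midpoints is geodesic.

The space $(Z,\rho)$ is doubling, so it has finite dimension. By (R3), there are $R_k\to0$ such that $(Z,\rho/R_k,o)$ converges to a sub-Finsler Carnot group $N$.

The map $h$ is also a quasi-dilation of $(Z,\rho)$. So there are uniformly quasisymmetric homeomorphisms $(Z,\rho)\to(Z,\rho/R_k)$ satisfying (E). By the Arzelà–Ascoli theorem, they and their inverses subconverge to mutually inverse quasisymmetries between $Z$ and $N$. The sub-Finsler metric on $N$ is bi-Lipschitz to a Carnot–Carathéodory metric. This proves Theorem E. ∎

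## 4. From Carnot groups to symmetric spaces

The following argument is Tukia's [T]. Dymarz, Fisher and Xie [DFX] extended it to Carnot groups. We give the proof because our actions need not be cocompact on triples.

**Proposition 4.1.** *Let $N$ be a Carnot group. Suppose that a countable group $\Gamma$ acts on $\hat N$ by uniformly quasi-Möbius homeomorphisms, with no global fixed point, and that almost every point is conical. Then $N$ is an Iwasawa group.*

*Proof.* Suppose not. Then $N$ is nonabelian, so $\dim N\ge3$. Let $Q$ be its homogeneous dimension, and let $\delta_t$ be its dilations.

*An invariant conformal structure.* Let $\mathcal S$ be the space of inner products on $V_1$ modulo scaling. It is a nonpositively curved symmetric space on which $\mathrm{GL}(V_1)$ acts isometrically. Fix $m_*\in\mathcal S$. By (R4), on an invariant conull set we can define
$$\mathcal O(x)=\{D\gamma(x)^*m_*:\gamma\in\Gamma\}.$$
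These sets are uniformly bounded, since the action is uniformly quasiconformal. The chain rule gives $D\gamma(x)^*\mathcal O(\gamma x)=\mathcal O(x)$. So the circumcentre $m(x)$ of $\mathcal O(x)$ is a bounded measurable function satisfying $D\gamma(x)^*m(\gamma x)=m(x)$.

*Rescaling.* Choose a conical point that is a Lebesgue point of $m$. After conjugating by a translation, it is the identity $1\in N$. Put $m_0=m(1)$, and use the Carnot–Carathéodory metric of an inner product representing $m_0$.

Choose $\gamma_j\in\Gamma$ with $\gamma_j(1)\to\alpha$, and $\gamma_j\to\alpha'\ne\alpha$ locally uniformly away from $1$. Fix $\zeta\notin\{\alpha,\alpha'\}$. Then $\gamma_j^{-1}\zeta\to1$, and $\gamma_j^{-1}\zeta\neq1$ for large $j$. Put
$$t_j=d(1,\gamma_j^{-1}\zeta),\qquad F_j=\delta_{1/t_j}\gamma_j^{-1}.$$
The map $F_j$ sends $\gamma_j(1)$, $\gamma_j(\infty)$ and $\zeta$ to $1$, $\infty$ and a point of the unit sphere. Both triples stay uniformly separated. So a subsequence of $(F_j)$ converges, together with its inverses, to a quasi-Möbius homeomorphism $F$. After passing to a further subsequence, $m_j=m\circ\delta_{t_j}$ converges to $m_0$ almost everywhere.

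Fix $\gamma\in\Gamma$. The maps $u_j=F_j\gamma F_j^{-1}$ preserve $m_j$, and they converge uniformly on $\hat N$ to $u=F\gamma F^{-1}$.

*The limit is conformal.* For a graded automorphism $D$, let $\|D\|$ be its operator norm on $V_1$. This is also its Lipschitz constant, so $|\det D|\ge\|D^{-1}\|^{-Q}$. Uniform quasiconformality therefore gives $\|Du_j\|^Q\le K\,Ju_j$ almost everywhere, with $K$ independent of $j$.

Let $\varepsilon>0$. Since $u_j$ preserves $m_j$, there is a neighbourhood $\mathcal U$ of $m_0$, independent of $j$, such that
$$\|Du_j(x)\|^Q\le(1+\varepsilon)Ju_j(x)$$
for almost every $x$ with $m_j(x)\in\mathcal U$ and $m_j(u_jx)\in\mathcal U$.

Let $B$ be a ball in $N\setminus\{u^{-1}(\infty)\}$. For large $j$, the sets $u_j(B)$ lie in a fixed ball $B'$. The sets $E_j=\{y\in B':m_j(y)\notin\mathcal U\}$ satisfy $|E_j|\to0$. Let $E\subset B$ be a measurable set on which $m_j\to m_0$ uniformly. For large $j$, we split $E$ according to whether $u_jx\in E_j$, and obtain
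$$\int_E\|Du_j\|^Q\le(1+\varepsilon)|u_j(B)|+K|E_j|.$$

The derivatives $Du_j|_{V_1}$ are bounded in $L^Q(B)$, and $u_j\to u$ uniformly. So they converge weakly to $Du|_{V_1}$. Also $\limsup|u_j(B)|\le|u(B)|$, since $u(B)$ is compact. Weak lower semicontinuity gives
$$\int_E\|Du\|^Q\le(1+\varepsilon)|u(B)|.$$
By Egorov's theorem, such sets $E$ exhaust $B$ up to a null set. Letting $\varepsilon\to0$, we get $\int_B\|Du\|^Q\le\int_BJu$. Since $B$ was arbitrary, $\|Du\|^Q\le Ju$ almost everywhere.

At such a point, $Du$ maps the unit ball onto a closed subset of full measure in the ball of radius $\|Du\|$. That subset is the whole ball, so $Du$ is a similarity.

By (R5), $u$ is affine on the connected set $N\setminus\{u^{-1}(\infty)\}$. Hence $u$ fixes $\infty$. Thus every $\gamma\in\Gamma$ fixes $F^{-1}(\infty)$, a contradiction. ∎

## 5. Proof of Theorem A

**Proposition 5.1.** *Let $f_n\colon X\to X'$ be $(L,A)$-quasi-isometries of weak cusped spaces. Suppose that there are $x_n\in X$ with $d(x_n,T)\to\infty$ and $d(f_nx_n,T')$ bounded. Then $X'$ is exceptional.*

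*Proof.* Compose $f_n$ with elements of $\Gamma$ and $\Gamma'$, and pass to a subsequence. We may then assume that all $x_n$ lie in one horoball $H_p$, and that the sequence $(f_nx_n)$ is bounded. By (2.1), $\beta_p(x_n)\to\infty$.

Put $\varphi_n=\partial f_n$. We may assume that $q_n=\varphi_n(p)$ converges to a point $q$. Let $Z=\partial X'\setminus\{q\}$, and let $\sigma$ be a visual metric on $\partial X'$.

*Step 1: a limit metric on $Z$.* Fix distinct $a,b\in Z$. For large $n$, the centres of the triangles $abq_n$ stay in a bounded set. Quasi-isometries coarsely preserve centres, so $x_n$ is uniformly close to a centre of the triangle with vertices $\varphi_n^{-1}a$, $\varphi_n^{-1}b$, $p$. By (2.2),
$$\ell_n:=d_p(\varphi_n^{-1}a,\varphi_n^{-1}b)\to\infty .$$
Define metrics on $\partial X'\setminus\{q_n\}$ by
$$d_n(x,y)=d_p(\varphi_n^{-1}x,\varphi_n^{-1}y)/\ell_n .$$
Then $d_n(a,b)=1$. By (R1), the metrics $d_n$ are uniformly quasi-Möbius equivalent to $\sigma$, with $q_n$ as the point at infinity. In particular, for a fixed $\eta$,
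$$\frac{d_n(x,y)}{d_n(x,z)}\le\eta\Big(\frac{\sigma(x,y)\,\sigma(z,q_n)}{\sigma(x,z)\,\sigma(y,q_n)}\Big).\tag{5.1}$$
This has three consequences.

1. Taking $(x,z)=(a,b)$ shows that the $d_n$ are uniformly bounded on each compact subset of $Z$, for large $n$.
2. Taking $z$ to be whichever of $a,b$ is $\sigma$-farther from $x$ gives $d_n(x,y)\le C\eta(C\sigma(x,y))$ on each such set.
3. Taking $(x,y)=(a,b)$ shows that $d_n(a,z_n)\to\infty$ whenever $z_n\to q$ and $z_n\ne q_n$.

By (1) and (2), a subsequence of $(d_n)$ converges locally uniformly to a continuous pseudometric $d$ on $Z$. Inequality (5.1), multiplied by $d_n(x,z)$, passes to the limit.

Given $x\ne y$, choose $z\in\{a,b\}$ with $d(x,z)\ge1/2$. The limit inequality, with $y$ and $z$ exchanged, shows that $d(x,y)>0$. It also shows that $d(a,z)\to\infty$ as $z\to q$. So $d$ is a proper unbounded metric inducing the topology of $Z$. The cross-ratio inequalities pass to the limit as well, so the identification $\hat Z=\partial X'$ is quasi-Möbius.

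*Step 2: $(Z,d)$ is homogeneous.* The group $\Gamma_p$ acts isometrically and cocompactly for $d_p$. So there is $\Delta$ such that all its orbits are $\Delta$-dense. Given $x,y\in Z$, we can therefore choose $g_n\in\varphi_n\Gamma_p\varphi_n^{-1}$ with
$$d_n(g_nx,y)\le\Delta/\ell_n\to0 .$$
Each $g_n$ is an isometry of $d_n$. By (1) and (3), for each $z\in Z$ the sequences $g_nz$ and $g_n^{-1}z$ eventually stay in a compact subset of $Z$.

Using a nonprincipal ultrafilter $\omega$, put $gz=\lim_\omega g_nz$ and $g'z=\lim_\omega g_n^{-1}z$. Since $d_n\to d$ locally uniformly, $g$ preserves $d$ and $gx=y$. Moreover,
$$d(gg'z,z)=\lim_\omega d_n(g_ng'z,z)=\lim_\omega d_n(g'z,g_n^{-1}z)=0,$$
so $g$ is onto.

*Step 3: conclusion.* The group $\Gamma'$ acts on $\hat Z$ by uniformly quasi-Möbius maps and does not fix $\infty$. With Step 2, this shows that the quasi-Möbius group of $\hat Z$ is 2-transitive. So we can conjugate a loxodromic element of $\Gamma'$ to a map with attracting point $\infty$ and repelling point in $Z$. Its iterates are uniformly quasi-Möbius and fix $\infty$, so it is a quasi-dilation of $Z$.

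Theorem E now applies. By §3.1, $Z$ is doubling and uniformly perfect. If $Z$ is uniformly disconnected, then (R2) and (R1) show that $X'$ is quasi-isometric to the 3-regular tree.

Otherwise $\partial X'$ is quasi-Möbius equivalent to $\hat N$ for a Carnot group $N$. All but countably many points are conical for $\Gamma'$. By Proposition 4.1, $N$ is an Iwasawa group. By (R5) and (R1), $X'$ is quasi-isometric to a negatively curved symmetric space. ∎

*Proof of Theorem A.* We may assume that a quasi-isometry $X\to X'$ exists, so that $X'$ is not exceptional either. All constants below depend only on $L$, $A$ and the two actions with their horoballs.

(1) Each point of $T'$ is uniformly close to some $f(x)$. By Proposition 5.1, $d(x,T)$ is then uniformly bounded. So $T'$ lies in a uniform neighbourhood of $f(T)$. The same argument for a quasi-inverse of $f$ shows that $f(T)$ lies in a uniform neighbourhood of $T'$. It follows that
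$$L^{-1}d(x,T)-C\le d(fx,T')\le L\,d(x,T)+C\qquad(x\in X).\tag{5.2}$$

(2) A boundary point is parabolic exactly when the distance to the thick part tends to infinity along a ray to it. This condition is preserved by (5.2) and the Morse lemma.

(3) Let $p'=\partial f(p)$ and $x\in S_p$. Let $\xi$ be a ray from $x$ to $p$, and $\xi'$ a ray from $fx$ to $p'$. By (2.1), $d(\xi(t),T)\ge t-C$. By (5.2) and the Morse lemma,
$$d(\xi'(t),T')\ge t/C-C .$$
If $fx\notin H'_{p'}$, then $\xi'$ meets $S'_{p'}\subset T'$, and it must do so at a time $t\le C^2$. If $fx\in H'_{p'}$, then $d(fx,S'_{p'})=d(fx,T')\le C$. In both cases $fx$ is uniformly close to $S'_{p'}$.

The same holds for a quasi-inverse, so $f(S_p)$ and $S'_{p'}$ are at uniformly bounded Hausdorff distance. By §2.3, $H_p$ is at uniformly bounded Hausdorff distance from the union of the rays from $S_p$ to $p$, and likewise in $X'$. The Morse lemma now gives (3).

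(4) The group $\Gamma_p$ acts coboundedly on $S_p$. Indeed, each point of $S_p$ is close to a point of bounded height on a line ending at $p$. An element of $\Gamma_p$ moves the other endpoint into a fixed compact subset of $\partial X\setminus\{p\}$. The points of bounded height on such lines form a bounded set.

The orbit map is thus a coarse equivalence $\Gamma\to T$ that matches the left cosets of members of $\mathbb P$ with the sets $S_p$, up to uniformly bounded Hausdorff distance. The same holds for $\Gamma'$. By (1) and the proof of (3), $f$ induces a coarse equivalence $\Gamma\to\Gamma'$ that matches peripheral cosets uniformly. A coarse equivalence of finitely generated groups is a quasi-isometry. ∎

## 6. Proofs of the corollaries

**Lemma 6.1.** *Let $X$ be a weak cusped space for $(\Gamma,\mathbb P)$.*

1. *If $X$ is quasi-isometric to a negatively curved symmetric space $\mathbb X$, then $(\Gamma,\mathbb P)$ is a lattice pair for $\mathbb X$.*
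2. *If $\Gamma$ is finitely generated and $X$ is quasi-isometric to the 3-regular tree, then $\mathbb P=\emptyset$.*

*Proof.* (1) This is the argument of [HH, §10]. The group $\Gamma$ quasi-acts on $\mathbb X$, and almost every boundary point is conical. Any such quasi-action is quasi-isometrically conjugate to an isometric action, by theorems of Sullivan, Tukia, Pansu, Chow, Hinkkanen and Markovic collected in [HH, Proposition 10.4]. The isometric action is proper and geometrically finite, with full limit set and the same parabolic subgroups. It has finite covolume by [B1].

(2) Suppose $p\in\Pi$. By (R1), $(\partial X\setminus\{p\},d_p)$ is quasisymmetric to the punctured boundary of the tree with its parabolic ultrametric. So it is uniformly disconnected.

On the other hand, $\Gamma_p$ is finitely generated [O], and it acts isometrically on this space with unbounded orbits. So for some fixed $r$, arbitrarily distant points of an orbit are joined by $r$-chains. This is a contradiction. ∎

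For finitely generated $\Gamma$, the boundary of every weak cusped space is uniformly perfect [HH, §6]. Both directions of (R1) therefore apply below.

*Proof of Corollary B.* Conditions (1) and (2) are equivalent by (R1). Condition (3) implies (1) by [HH, Theorems 1.2 and 1.3].

Assume (1). If $X$ is not exceptional, Theorem A(4) gives a quasi-isometry of pairs. If $X$ is quasi-isometric to a symmetric space, apply Lemma 6.1(1) to both pairs. If $X$ is quasi-isometric to the tree, both peripheral families are empty by Lemma 6.1(2), so $X$ and $X'$ are Cayley graphs. In each case (3) holds.

The map $\operatorname{QI}(X)\to\operatorname{QS}(\partial X)$ is an isomorphism by (R1). The extension map $\operatorname{QI}(\Gamma,\mathbb P)\to\operatorname{QI}(X)$ is injective, because an extension restricts coarsely to the original map on an orbit.

If the pair is not a lattice pair, the case analysis above shows that every self-quasi-isometry $f$ of $X$ induces a quasi-isometry of the pair. Its extension is boundedly close to $f$ on an orbit. The orbit accumulates at every boundary point, so the two maps have the same boundary map. Hence they define the same element of $\operatorname{QI}(X)$. ∎

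*Proof of Corollary C.* If (1) holds, take $X=\mathbb X$. Its isometry group is transitive on $\mathbb X$ and on $\partial\mathbb X$, which gives (2) and (3).

If (2) holds, then self-quasi-isometries of $X$ with uniform constants send a point of $T$ arbitrarily deep into a horoball. So conclusion (1) of Theorem A fails. If (3) holds, the quasisymmetry extends to a quasi-isometry for which conclusion (2) of Theorem A fails. In either case $X$ is exceptional, and Lemma 6.1 shows that the pair is a lattice pair. ∎

*Proof of Corollary D.* The fundamental groups are finitely generated and torsion-free, and they act cusp-uniformly on the universal covers [B1]. The boundaries are spheres, so the covers are not quasi-isometric to a tree. Apply Theorem A(4) or Lemma 6.1(1). ∎
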